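# Quaternion algebras and the $m$-step solvable Neukirch–Uchida theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Saïdi and Tamagawa proved that an isomorphism between the maximal $(m+3)$-step solvable Galois groups of two number fields is induced, on the $m$-step solvable quotients, by an isomorphism of fields. We give a short proof, which needs only $m+2$ steps for every $m\ge 0$. In particular, a number field is determined by its maximal metabelian Galois group. The proof rests on the classification of quaternion algebras, Bauer's theorem on split primes, and Kummer theory.

**Contents**

- §0. Introduction/Main results
- §1. The local theory
  - 1.1. Relations between quaternion algebras
  - 1.2. Correspondence of primes
  - 1.3. Residue characteristics
- §2. Proof of Theorem 1
- §3. Proof of Theorem 2

## §0. Introduction/Main results

For a number field $K$, set $K_0=K$, let $K_{m+1}$ be the maximal abelian extension of $K_m$, and write $G_K^m=\operatorname{Gal}(K_m/K)$. By the theorem of Neukirch and Uchida (cf. [Neukirch1], [Uchida1], [Uchida2]), every isomorphism between the absolute, or the maximal prosolvable, Galois groups of number fields $K$ and $L$ comes from a field isomorphism. Saïdi and Tamagawa showed that finitely many steps of the derived series suffice (cf. [Saïdi-Tamagawa], Theorems 1 and 2).

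**Saïdi–Tamagawa Theorem.** *If $G_K^3\simeq G_L^3$, then $K\simeq L$. More generally, let $m\ge0$, and suppose that $\tau_m:G_K^m\to G_L^m$ is induced by an isomorphism $G_K^{m+3}\to G_L^{m+3}$. Then $\tau_m$ is conjugation by a field isomorphism $K_m\to L_m$. The latter is unique if $m\ge2$, and its restriction to $K$ is unique if $m=1$.*

We reprove this theorem in the following stronger form. Put $V_K=K^\times/K^{\times2}$. By Kummer theory $V_K=\operatorname{Hom}(G_K^2,\mathbb Z/2)$, so an isomorphism $\tau:G_K^2\to G_L^2$ induces an isomorphism $\tau_*:V_K\to V_L$.

**Theorem 1.** *Let $\tau:G_K^2\to G_L^2$ be an isomorphism of profinite groups. Then there is exactly one field isomorphism $\sigma:K\to L$ which agrees with $\tau_*$ on a subgroup of finite index of $V_K$.*

**Theorem 2.** *Let $m\ge0$, let $\tau:G_K^{m+2}\to G_L^{m+2}$ be an isomorphism of profinite groups, and let $\tau_m:G_K^m\to G_L^m$ be the isomorphism it induces.*

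*(i) There is a field isomorphism $\sigma_m:K_m\to L_m$ with $\sigma_m(K)=L$ and $\tau_m(g)=\sigma_mg\sigma_m^{-1}$ for all $g\in G_K^m$.*

*(ii) Any two such isomorphisms coincide if $m\ge2$, and coincide on $K$ if $m=1$.*

An isomorphism at level $m+3$ induces one at level $m+2$, so these statements contain the whole Saïdi–Tamagawa theorem.

The original proof studies the solvable quotients of local Galois groups and the intersections of decomposition groups. It characterises decomposition groups through the cohomology of closed subgroups, and recovers the cyclotomic character and Frobenius elements. It then appeals to [Cornelissen-de Smit-Li-Marcolli-Smit] and to the proof in [Uchida2]. We use none of these results, and cohomology enters only through one cochain identity.

In our *local theory* (§1), a prime $\mathfrak p$ of $K$ is represented by the group of classes in $V_K$ which are squares at $\mathfrak p$. Quaternion algebras over $K$ show that $\tau_*$ matches these groups with their analogues for $L$. Counting quaternion algebras over abelian extensions of *odd* degree then shows that odd residue characteristics are preserved. In §2, we read off the field isomorphism at a single completely split prime number. Theorem 2(i) follows by applying Theorem 1 to the finite Galois subextensions of $K_m/K$, and Theorem 2(ii) is a short argument with radicals (§3).

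**Relation to other works.**

- For $m\ge1$, Theorem 2 was proved by Mao (cf. [Mao], Corollary 3.3). That proof uses the local theory and the recovery of the cyclotomic character from [Saïdi-Tamagawa], together with a theorem of [Hoshi] on Frobenius-preserving homomorphisms. As in Mao's argument, we deduce equivariance and compatibility from uniqueness at each finite level.

- Theorem 1 answers Question 1 in the introduction of [Saïdi-Tamagawa], which is recorded as open in [Koymans-Pagano]. We know of no earlier proof. We have not seen the related work of Tachihara and Tsujimura cited in arXiv:2612.06709, nor the work in progress of Pop and Topaz mentioned in [Karshon-Shusterman].

- It is well known that relations between cup products can be seen in a small Galois group (cf. [Mináč-Spira], and [Saïdi-Tamagawa], Lemma 1.16). Lemma 1.1 is a version of this. Proposition 1.2 is essentially the matching of primes of Witt equivalent number fields (cf. [Perlis-Szymiczek-Conner-Litherland], [Szymiczek]). Witt equivalence need not preserve residue characteristics, and the ingredient we add is the count in Proposition 1.3.

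- The argument of §2 is a variant of the reconstruction of field isomorphisms from characters and their local behaviour (cf. [Cornelissen-de Smit-Li-Marcolli-Smit], [Smit], [Hoshi]). The idea of using an auxiliary extension whose conjugates are independent is already present in Uchida's work.

No result from these works is assumed below.

### Notations

- Number fields are subfields of a fixed algebraic closure $\overline{\mathbb Q}$. For $E\subset\overline{\mathbb Q}$ we write $G_E=\operatorname{Gal}(\overline{\mathbb Q}/E)$. Homomorphisms and cochains on profinite groups are continuous.

- For a number field $E$ and $b\in V_E$, we write $\chi_b:G_E\to\mathbb Z/2$ for the character with $g\sqrt b=(-1)^{\chi_b(g)}\sqrt b$. A field embedding and the map it induces on square classes are denoted by the same letter. An embedding $F\to E$ of number fields has finite kernel on $V_F$, since $E$ has only finitely many subfields.

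- A *prime* of $E$ means a nonarchimedean or real place. Complex places are excluded throughout. We write $E_{\mathfrak p}$ for the completion at $\mathfrak p$, and $S_{\mathfrak p}\subset V_E$ for the subgroup of classes which are squares in $E_{\mathfrak p}$.

- For $a,b\in V_E$, we write $(a,b)\in\operatorname{Br}(E)[2]$ for the class of the associated quaternion algebra, and set $(a,V_E)=\{(a,b)\mid b\in V_E\}$. For $\alpha\in\operatorname{Br}(E)[2]$, we write $\operatorname{Ram}(\alpha)$ for the set of primes at which $\alpha$ is locally nontrivial.

- For homomorphisms $f,g:A\to B$ of multiplicative abelian groups, we write $f\sim g$ if they agree on a subgroup of finite index, or equivalently if $f/g$ has finite image. This equivalence relation is compatible with composition. It may be checked after composing with a homomorphism $B\to C$ with finite kernel.

Besides Kummer theory and elementary ramification theory, we use the following classical facts about a number field $E$.

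**(A)** (Weak approximation.) For every finite set $T$ of primes, the map $V_E\to\prod_{\mathfrak p\in T}E_{\mathfrak p}^\times/E_{\mathfrak p}^{\times2}$ is surjective. Each factor is finite and nontrivial. In particular, $S_{\mathfrak p}\not\subset S_{\mathfrak q}$ if $\mathfrak p\neq\mathfrak q$.

**(B)** (Albert–Brauer–Hasse–Noether.) The map $\operatorname{Ram}$ is an isomorphism from $\operatorname{Br}(E)[2]$ onto the group of finite sets of primes of even cardinality, under symmetric difference (cf. [Neukirch-Schmidt-Wingberg], (8.1.17)).

**(C)** The isomorphism $H^2(G_E,\mathbb Z/2)\simeq\operatorname{Br}(E)[2]$ takes $\chi_b\cup\chi_a$ to $(a,b)$. A class $\alpha\in\operatorname{Br}(E)[2]$ lies in $(a,V_E)$ if and only if $E(\sqrt a)$ splits it (cf. [Serre], Chapter XIV, §§1–2). A quadratic extension of a local field splits the Brauer class of order $2$, so (B) gives
$$\alpha\in(a,V_E)\iff a\notin S_{\mathfrak p}\ \text{ for every }\mathfrak p\in\operatorname{Ram}(\alpha).$$

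**(D)** (Bauer.) A prime number splits completely in $E$ if and only if it does so in the normal closure of $E/\mathbb Q$, and infinitely many prime numbers do. Two number fields with the same completely split prime numbers, up to finitely many exceptions, have the same normal closure (cf. [Neukirch2], Chapter VII, §13).

## §1. The local theory

In §§1–2 we fix an isomorphism $\tau:G_K^2\to G_L^2$.

Let $E/K$ be a finite abelian extension. Then $\tau$ maps $\operatorname{Gal}(K_2/E)$ onto $\operatorname{Gal}(L_2/E')$ for an abelian extension $E'/L$ of the same degree. Every quadratic extension of $E$ lies in $K_2$, so $V_E=\operatorname{Hom}(\operatorname{Gal}(K_2/E),\mathbb Z/2)$, and likewise for $E'$. We obtain an isomorphism
$$V_E\to V_{E'},\qquad b\mapsto b',\qquad\text{where }\chi_{b'}\circ\tau=\chi_b .$$
For $E=K$ this is $\tau_*$. These isomorphisms commute with the natural maps $V_K\to V_E$ and $V_L\to V_{E'}$, which are given by restriction of characters.

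### 1.1. Relations between quaternion algebras

Let $B_E\subset\operatorname{Br}(E)[2]$ be the subgroup generated by the classes $(a,b)$ with $a\in V_K$ and $b\in V_E$. Note that the first entry is required to come from $K$. Define $B_{E'}$ in the same way, with first entries from $L$.

**Lemma 1.1.** *There is an isomorphism $B_E\to B_{E'}$, $\alpha\mapsto\alpha'$, which takes $(a,b)$ to $(a',b')$ for all $a\in V_K$ and $b\in V_E$. In particular, it maps $(a,V_E)$ onto $(a',V_{E'})$.*

*Proof.* Let $a_1,\dots,a_n\in V_K$ and $b_1,\dots,b_n\in V_E$. We must show that $\sum_i(a_i,b_i)=0$ if and only if $\sum_i(a_i',b_i')=0$. By (C), the first relation holds if and only if there is a cochain $c:G_E\to\mathbb Z/2$ with
$$c(gh)=c(g)+c(h)+\sum_i\chi_{b_i}(g)\chi_{a_i}(h)\qquad\text{for all }g,h.\tag{1.1}$$
The characters $\chi_{a_i}$ vanish on $G_{K_1}$, so any solution satisfies $c(gh)=c(g)+c(h)$ for $g\in G_E$ and $h\in G_{K_1}$. In particular, $c$ is a homomorphism on $G_{K_1}$, and vanishes on its closed commutator subgroup $G_{K_2}$. Hence $c(gh)=c(g)$ for $h\in G_{K_2}$.

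Thus the first relation holds if and only if (1.1) has a solution on $\operatorname{Gal}(K_2/E)$. The same applies to the second relation and $\operatorname{Gal}(L_2/E')$, and $\tau$ carries one equation to the other. ∎

### 1.2. Correspondence of primes

**Proposition 1.2.** *There is a bijection $\mathfrak p\mapsto\mathfrak p'$ from the primes of $K$ to the primes of $L$ such that $\tau_*(S_{\mathfrak p})=S_{\mathfrak p'}$.*

*Proof.* By (A) and (C), we have $B_K=\operatorname{Br}(K)[2]$ and $B_L=\operatorname{Br}(L)[2]$. Let $\mathfrak p$ be a prime of $K$. By (B), the classes unramified at $\mathfrak p$ form a proper subgroup of $B_K$, while the classes ramified at exactly two primes generate $B_L$. So there is $\alpha\in B_K$ such that $\mathfrak p\in\operatorname{Ram}(\alpha)$ and $\operatorname{Ram}(\alpha')$ consists of two primes $\mathfrak q_1,\mathfrak q_2$.

By (C) and Lemma 1.1,
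$$a\in S_{\mathfrak p}\ \Longrightarrow\ \alpha\notin(a,V_K)\ \Longrightarrow\ \alpha'\notin(a',V_L)\ \Longrightarrow\ a'\in S_{\mathfrak q_1}\cup S_{\mathfrak q_2}.$$
No group is the union of two proper subgroups. Therefore $\tau_*(S_{\mathfrak p})\subset S_{\mathfrak q}$ for some $\mathfrak q\in\{\mathfrak q_1,\mathfrak q_2\}$.

The same argument for $\tau^{-1}$ gives a prime $\mathfrak r$ of $K$ with $S_{\mathfrak q}\subset\tau_*(S_{\mathfrak r})$. Then $S_{\mathfrak p}\subset S_{\mathfrak r}$, so $\mathfrak r=\mathfrak p$ by (A), and $\tau_*(S_{\mathfrak p})=S_{\mathfrak q}$. By (A) again, this equality determines $\mathfrak q$, and we set $\mathfrak p'=\mathfrak q$. The construction for $\tau^{-1}$ gives the inverse map. ∎

### 1.3. Residue characteristics

**Proposition 1.3.** *Let $E/K$ be a finite abelian extension of odd degree, and $\mathfrak p$ a prime of $K$. Then $E$ has as many primes above $\mathfrak p$ as $E'$ has above $\mathfrak p'$.*

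*Proof.* Consider the subset
$$W_{\mathfrak p}=\bigcap_{a\in V_K\setminus S_{\mathfrak p}}(a,V_E)$$
of $B_E$. Let $\mathfrak P$ be a prime of $E$. If $\mathfrak P$ lies above $\mathfrak p$, then $[E_{\mathfrak P}:K_{\mathfrak p}]$ is odd, so every $a\in V_K\setminus S_{\mathfrak p}$ remains a nonsquare at $\mathfrak P$. If $\mathfrak P$ does not lie above $\mathfrak p$, then some $a\in V_K\setminus S_{\mathfrak p}$ is a square at $\mathfrak P$, by (A).

It follows from (C) that $W_{\mathfrak p}$ consists of all classes in $\operatorname{Br}(E)[2]$ which are ramified only above $\mathfrak p$. By (B), it has $2^{r-1}$ elements, where $r$ is the number of primes of $E$ above $\mathfrak p$. (No place above $\mathfrak p$ is complex, as the local degrees are odd, so $r\geq 1$.) The same holds for the subset $W_{\mathfrak p'}$ of $B_{E'}$. By Lemma 1.1 and Proposition 1.2, the isomorphism $B_E\to B_{E'}$ maps $W_{\mathfrak p}$ onto $W_{\mathfrak p'}$. ∎

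**Corollary 1.4.** *Let $l$ be an odd prime number. Then $\mathfrak p$ lies above $l$ if and only if $\mathfrak p'$ does.*

*Proof.* Let $D_{\mathfrak p}$ be the decomposition group at $\mathfrak p$ in the pro-$l$ part of $G_K^1$. It is the intersection of the open subgroups containing it. These correspond to the finite abelian $l$-extensions of $K$ in which $\mathfrak p$ splits completely. By Proposition 1.3, $\tau$ therefore induces an isomorphism $D_{\mathfrak p}\simeq D_{\mathfrak p'}$.

It remains to check that $D_{\mathfrak p}$ has a quotient isomorphic to $\mathbb Z_l^2$ exactly when $\mathfrak p\mid l$. If $\mathfrak p$ is real, then $D_{\mathfrak p}$ is trivial. If $\mathfrak p\nmid l$ is nonarchimedean, then $D_{\mathfrak p}$ is the Galois group of a tamely ramified abelian extension of $K_{\mathfrak p}$, so its inertia subgroup is finite, with procyclic quotient.

If $\mathfrak p\mid l$, then the decomposition group at $\mathfrak p$ in the full cyclotomic extension $K(\mu_\infty)/K$ is an open subgroup of $\operatorname{Gal}(\mathbb Q_l(\mu_\infty)/\mathbb Q_l)\simeq\widehat{\mathbb Z}\times\mathbb Z_l^\times$. Its pro-$l$ part is isomorphic to $\mathbb Z_l^2$ and is a quotient of $D_{\mathfrak p}$. ∎

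## §2. Proof of Theorem 1

We have to find a unique isomorphism $\sigma:K\to L$ with $\sigma\sim\tau_*$. Uniqueness is given by the following lemma.

**Lemma 2.1.** *Let $\sigma_1,\sigma_2:F\to F'$ be isomorphisms of number fields. If $\sigma_1\sim\sigma_2$ on $V_F$, then $\sigma_1=\sigma_2$.*

*Proof.* Put $\rho=\sigma_2^{-1}\sigma_1$. The elements $\rho(x)/x$, for $x\in F^\times$, lie in finitely many square classes. So, outside a fixed finite set of primes, they all have even valuation. Choose a prime $\mathfrak p$ outside this set, lying above a prime number $p$ which splits completely in $F$.

The primes above $p$ correspond to the embeddings $F\to\mathbb Q_p$, so $\operatorname{Aut}(F)$ permutes them freely. If $\rho\ne1$, then (A) gives $x$ with odd valuation at $\mathfrak p$ and even valuation at $\rho^{-1}\mathfrak p$. Then $\rho(x)/x$ has odd valuation at $\mathfrak p$, a contradiction. ∎

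We now construct $\sigma$.

*Step 1. Normal closures.* By Corollary 1.4, $K$ and $L$ have the same number of primes above each odd prime number $p$. Taking the maximum over $p$ gives $[K:\mathbb Q]=[L:\mathbb Q]$. Hence the same odd prime numbers split completely in $K$ and in $L$. By (D), the two fields have the same normal closure $N$. Write $J$ for the set of embeddings $K\to N$.

Let $x\in V_K$. A prime number $p$ splits completely in $K(\sqrt x)$ if and only if it splits completely in $K$ and $x\in S_{\mathfrak p}$ for all $\mathfrak p\mid p$. By Proposition 1.2, Corollary 1.4 and (D), the fields $K(\sqrt x)$ and $L(\sqrt{x'})$ therefore have the same normal closure, namely
$$N\bigl(\sqrt{j(x)}\ \big|\ j\in J\bigr).\tag{2.1}$$

*Step 2. A split prime.* Fix an odd prime number $p$ which splits completely in $N$, and regard $N$ as a subfield of $\mathbb Q_p$. The primes of $K$ above $p$ are then in bijection with $J$. A class $x$ is a square at the prime attached to $j$ if and only if $j(x)$ is a square in $\mathbb Q_p$. The same applies to $L$.

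Choose $\mathfrak p\mid p$, and let $\iota:K\to N$ and $\iota':L\to N$ be the embeddings attached to $\mathfrak p$ and $\mathfrak p'$. Let $X\subset V_K$ be the set of classes which are nonsquares at $\mathfrak p$ and squares at all other primes above $p$. It is nonempty by (A). For $x\in X$, the class $x'$ is a nonsquare at $\mathfrak p'$ and a square at all other primes of $L$ above $p$. We claim that
$$\iota(K)=\iota'(L),\qquad\text{and}\qquad\iota(x)=\iota'(x')\ \text{ in }V_N\ \text{ for all }x\in X.\tag{2.2}$$

Let $x\in X$. The class $\iota'(x')$ becomes a square in the field (2.1). By Kummer theory, there is a subset $A\subset J$ with $\iota'(x')=\prod_{j\in A}j(x)$ in $V_N$. Applying $\gamma\in\operatorname{Gal}(N/\mathbb Q)$ gives
$$(\gamma\iota')(x')=\prod_{j\in A}(\gamma j)(x).$$
The left side is a nonsquare in $\mathbb Q_p$ exactly when $\gamma\iota'=\iota'$. A factor on the right is a nonsquare in $\mathbb Q_p$ exactly when $\gamma j=\iota$, and this happens for at most one $j$. Thus
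$$\gamma\iota'=\iota'\iff\gamma^{-1}\iota\in A.\tag{2.3}$$

Taking $\gamma=1$ shows that $\iota\in A$. By (2.3), every $\gamma$ which fixes $\iota(K)$ pointwise then fixes $\iota'(L)$ pointwise. So $\iota'(L)\subset\iota(K)$, and equality holds because the degrees agree.

Finally, write any $j\in A$ as $\gamma^{-1}\iota$. By (2.3), $\gamma$ fixes $\iota'(L)=\iota(K)$ pointwise, so $j=\iota$. Hence $A=\{\iota\}$, which proves (2.2).

*Step 3. End of proof.* Define $\sigma=(\iota')^{-1}\iota:K\to L$. By (2.2), the homomorphisms $\iota'\sigma$ and $\iota'\tau_*$ from $V_K$ to $V_N$ agree on $X$. The set $X$ is a nonempty union of cosets of $\bigcap_{\mathfrak q\mid p}S_{\mathfrak q}$, so it generates a subgroup of finite index in $V_K$. Thus $\iota'\sigma\sim\iota'\tau_*$. Since $\iota':V_L\to V_N$ has finite kernel, we obtain $\sigma\sim\tau_*$. Theorem 1 is proved. ∎

## §3. Proof of Theorem 2

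Now let $\tau:G_K^{m+2}\to G_L^{m+2}$ be an isomorphism.

*Proof of (i).* Let $F/K$ be a finite Galois subextension of $K_m/K$. Then $\tau$ maps $U=\operatorname{Gal}(K_{m+2}/F)$ onto $\operatorname{Gal}(L_{m+2}/F')$ for a finite Galois subextension $F'/L$ of $L_m/L$. As $F\subset K_m$, we have $F_2\subset K_{m+2}$. So the maximal metabelian quotient of $U$ is $G_F^2$, and similarly for $F'$.

Thus $\tau$ induces an isomorphism $G_F^2\to G_{F'}^2$. Let $t_F:V_F\to V_{F'}$ be the associated map, so that $\chi_{t_F(x)}\circ\tau=\chi_x$ on $U$. Theorem 1 provides a field isomorphism $\sigma_F:F\to F'$ with $\sigma_F\sim t_F$.

Let $g\in G_K^{m+2}$. The identity $\chi_{gx}(ghg^{-1})=\chi_x(h)$, for $x\in V_F$ and $h\in U$, and its analogue for $F'$ show that $t_F\circ g=\tau(g)\circ t_F$. Hence $\sigma_F\circ g\sim\tau(g)\circ\sigma_F$ on $V_F$. By Lemma 2.1,
$$\sigma_F\circ g=\tau(g)\circ\sigma_F\quad\text{on }F.\tag{3.1}$$

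Let $F\subset E$ be two such subextensions. Applying (3.1) for $E$ to the elements of $U$, we see that $\sigma_E(F)=F'$. The maps $t_F$ and $t_E$ commute with the natural maps $V_F\to V_E$ and $V_{F'}\to V_{E'}$, and the last of these has finite kernel. So $\sigma_E\sim t_E$ implies $\sigma_E|_F\sim t_F$. By Lemma 2.1, $\sigma_E|_F=\sigma_F$.

The $\sigma_F$ therefore glue to an isomorphism $\sigma_m:K_m\to L_m$. It maps $K$ onto $L$, and (3.1) gives $\tau_m(g)=\sigma_mg\sigma_m^{-1}$ for all $g\in G_K^m$. ∎

*Proof of (ii).* Let $m\ge1$. Two isomorphisms as in (i) differ by an automorphism $\rho$ of $K_m$ which commutes with $G_K^m$. Every intermediate field of $K_m/K$ is the fixed field of a subgroup of $G_K^m$, so $\rho$ maps it onto itself.

Let $F/K$ be a finite subextension of $K_{m-1}/K$, and let $x\in F^\times$. Since $F(\sqrt x)\subset K_m$, we have
$$F(\sqrt{\rho(x)})=\rho\bigl(F(\sqrt x)\bigr)=F(\sqrt x).$$
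Thus $\rho$ acts trivially on $V_F$, and hence on $F$ by Lemma 2.1. So $\rho$ is the identity on $K_{m-1}$. This settles the case $m=1$.

Let $m\ge2$. Then $K_{m-1}$ contains all roots of unity, so $K_m$ is generated over $K_{m-1}$ by radicals. Fix $x\in K_{m-1}^\times$. For $n\ge1$, choose $y\in K_m$ with $y^n=x$, and put $\zeta_n=\rho(y)/y$. This root of unity does not depend on the choice of $y$, because $\rho$ fixes all roots of unity. In particular, $\zeta_{nk}^k=\zeta_n$ for all $k\ge1$.

If $g\in\operatorname{Gal}(K_m/K(x))$, then $gy$ is another $n$-th root of $x$, so
$$g(\zeta_n)=\rho(gy)/gy=\zeta_n .$$
Hence every $\zeta_n$ lies in the number field $K(x)$. If $w$ is the number of roots of unity in $K(x)$, then $\zeta_n=\zeta_{nw}^w=1$. So $\rho$ fixes every radical, and $\rho=1$. Theorem 2 is proved. ∎

## References

[Cornelissen-de Smit-Li-Marcolli-Smit] Cornelissen, G., de Smit, B., Li, X., Marcolli, M. and Smit, H., Characterization of global fields by Dirichlet L-series, Res. Number Theory 5 (2019), Art. 7.

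[Hoshi] Hoshi, Y., Homomorphisms of global solvably closed Galois groups compatible with cyclotomic characters, Tohoku Math. J. 77 (2025).

[Karshon-Shusterman] Karshon, I. and Shusterman, M., Pro-$\ell$-by-cyclotomic and tamely ramified variants of the Neukirch-Uchida Theorem, arXiv:2601.01251.

[Koymans-Pagano] Koymans, P. and Pagano, C., Two-step nilpotent extensions are not anabelian, arXiv:2301.10342.

[Mao] Mao, Y., Open homomorphisms between $m$-step solvable Galois groups of number fields, arXiv:2611.24495.

[Mináč-Spira] Mináč, J. and Spira, M., Witt rings and Galois groups, Ann. of Math. 144 (1996), 35–60.

[Neukirch1] Neukirch, J., Kennzeichnung der $p$-adischen und der endlichen algebraischen Zahlkörper, Invent. Math. 6 (1969), 296–314.

[Neukirch2] Neukirch, J., Algebraic number theory, Grundlehren Math. Wiss. 322, Springer, 1999.

[Neukirch-Schmidt-Wingberg] Neukirch, J., Schmidt, A. and Wingberg, K., Cohomology of number fields, second edition, Grundlehren Math. Wiss. 323, Springer, 2008.

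[Perlis-Szymiczek-Conner-Litherland] Perlis, R., Szymiczek, K., Conner, P. E. and Litherland, R., Matching Witts with global fields, Contemp. Math. 155 (1994), 365–387.

[Saïdi-Tamagawa] Saïdi, M. and Tamagawa, A., The $m$-step solvable anabelian geometry of number fields, arXiv:1909.08829.

[Serre] Serre, J.-P., Local fields, Graduate Texts in Mathematics 67, Springer, 1979.

[Smit] Smit, H., L-series and isomorphisms of number fields, arXiv:1901.06198.

[Szymiczek] Szymiczek, K., Matching Witts locally and globally, Math. Slovaca 41 (1991), 315–330.

[Uchida1] Uchida, K., Isomorphisms of Galois groups, J. Math. Soc. Japan 28 (1976), 617–620.

[Uchida2] Uchida, K., Isomorphisms of Galois groups of solvably closed Galois extensions, Tôhoku Math. J. 31 (1979), 359–362.
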